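\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2cm,a4paper]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{asump}{Assumption}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\br}[1]{\langle #1\rangle}

\title[A first-order scheme for the Boltzmann process]{A first-order tamed scheme and sharp propagation of chaos for McKean--Vlasov SDEs with super-linear jumps\\ (the Boltzmann equation with hard potentials)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Boltzmann process with hard potentials solves a McKean--Vlasov SDE whose jump coefficient grows super-linearly, has infinite activity and falls outside the usual monotonicity theory. We give an explicit tamed particle scheme for it that conserves momentum and energy. With $N$ particles and $n$ time steps, the path of a particle can be coupled with the exact solution so that the expected maximal error on the grid is $O(n^{-1}+N^{-1})$. Empirical averages of Lipschitz path functionals have root-mean-square error $O(n^{-1}+N^{-1/2})$. The results cover hard spheres and all inverse-power hard potentials without angular cutoff, and require finitely many moments. Letting $n\to\infty$, we obtain propagation of chaos for Kac's particle system at rate $N^{-1}$ on path space and at rate $N^{-1/2}$ for observables. Both rates are sharp. The main tool is a coercivity estimate for the linearised scheme in weighted H\"older norms.
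\end{abstract}

\maketitle
\noindent\textbf{Keywords.} McKean--Vlasov equation, super-linear jump coefficient, Boltzmann equation, Kac's particle system, tamed scheme, propagation of chaos.

\medskip
\noindent\textbf{AMS Subject Classifications.} 65C30, 65C35, 60K35, 82C40.

\section{Introduction}

Fix $d\ge2$, $T>0$, $\eta\in(0,1]$ and a possibly infinite measure $\nu$ on the set $(0,\pi/2]$ of deflection angles. Let $n_p$ be a Poisson random measure with marks $z=(r,\theta,\omega)$ in $Z=(0,\infty)\times(0,\pi/2]\times(0,1)$ and intensity $dt\,dr\,\nu(d\theta)\,d\omega$. For $u\in\R^d$ and a unit vector $e\perp u$, set
\[
a(u,\theta,e)=-\sin^2(\theta/2)\,u+\sin(\theta/2)\cos(\theta/2)\,|u|\,e .
\]
An elastic collision changes velocities $v,v_*$ into $v+a$, $v_*-a$, where $u=v-v_*$. The vector $e$ is always chosen uniformly. We study the McKean--Vlasov SDE
\begin{equation}\label{eq:sde}
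x_t=x_0+\int_0^t\!\int_Z\gamma(x_{s-},f_s,z)\,n_p(ds,dz),\qquad
\gamma(v,f,z)=1_{\{r\le|v-v_*|^\eta\}}\,a(v-v_*,\theta,e).
\end{equation}
Here $f_s$ is the law of $x_s$, and $\omega$ is used to draw $v_*$ from $f$ and then to draw $e$. This equation goes back to Tanaka \cite{Tan}. Its marginals solve the spatially homogeneous Boltzmann equation
\begin{equation}\label{eq:boltz}
\frac d{dt}f_t(\varphi)=(f_t\otimes f_t)(Q\varphi),\qquad
Q\varphi(v,v_*)=|u|^\eta\int E[\varphi(v+a)-\varphi(v)]\,\nu(d\theta).
\end{equation}
The square integral of $\gamma$ over $Z$ grows like $|v|^{2+\eta}$, so the jump coefficient is super-linear.

The associated \emph{interacting particle system} $(x^{i,N}_t)_{i\le N}$ is that of Kac \cite{Kac}. It starts from $N$ independent copies of $x_0$, and each unordered pair collides with angle $\theta$ at rate $\kappa_N|u|^\eta\nu(d\theta)$. We take $\kappa_N=1/(N-1)$ for even $N$ and $\kappa_N=1/N$ for odd $N$. A numerical method has to approximate both $f_t$ by particles and the particles by finitely many steps. This paper estimates both errors.

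\subsection*{Existing Results}
Taming, introduced for SDEs in \cite{HJK}, was applied to McKean--Vlasov equations with super-linear jumps in \cite{Nee}, with strong order $1/2$. Biswas, Kumar, Reisinger and Schwarz \cite{BKRS} then reached orders arbitrarily close to one with a Milstein-type scheme. They assume finite jump activity, differentiable coefficients and mean-square monotonicity, and their particle error has the dimension-dependent rate of an empirical measure. The multilevel Picard method of \cite{NNS} allows infinite activity but requires global Lipschitz conditions. None of these results applies to \eqref{eq:sde}.

When the total collision rate is bounded, Graham and M\'el\'eard \cite{GM} proved propagation of chaos for $k$ paths at rate $k^2/N$ in total variation. Their constant grows exponentially with that bound. Mischler and Mouhot \cite{MM} obtained quantitative results for Maxwell molecules and hard spheres. For hard spheres, Norris \cite{Nor} proved the optimal Wasserstein rate $N^{-1/3}$ for the empirical measure in $\R^3$; see also \cite{Hey19}.

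Less is known for hard potentials without cutoff. Under exponential moment conditions, the empirical measure converges in $\mathcal W_2$ at a rate arbitrarily close to $N^{-1/6}$. This is due to Fournier and Mischler \cite{FM} for Nanbu's system and to Liu, Xu and Zhang \cite{LXZ} for Kac's. Under polynomial moment conditions, Heydecker \cite{Hey22} proved well-posedness of \eqref{eq:boltz} and a logarithmic rate for Kac's system. We know of no better rates for marginals or observables in this case.

Time-discrete particle methods originate with Nanbu \cite{Nan} and Babovsky \cite{Bab}. Rates under global Lipschitz-type conditions are given in \cite{AB,BP}.

\subsection*{Challenges and Novelty}
There are three difficulties. First, stability estimates for \eqref{eq:sde} lose a factor $|v|^\eta$, and there is no external drift to absorb it. Following an idea of \cite{FH,Hey22}, we use a high polynomial weight, whose decrease in collisions compensates for this loss. We prove such an estimate for the linearised tamed scheme, on path space and for the two H\"older exponents $1$ and $1/2$ (Lemma \ref{lem:key}).

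Second, couplings through the empirical measure cannot give the rate $1/N$. We instead expand along the nonlinear flow, as in \cite{Gru,Kol,MM,CST}. This normally requires smooth test functions, whereas a pathwise bound requires Lipschitz ones. The new observation is that the second-order term for a \emph{Lipschitz} test function is controlled by the square of a dual \emph{$1/2$-H\"older} norm (Lemmas \ref{lem:reg} and \ref{lem:taylor}). This needs $\int\theta^{1/2}\nu(d\theta)<\infty$, which among inverse power laws holds exactly for the hard potentials.

Third, an explicit step must cope with an infinite collision rate. We pair the particles at random as in \cite{Bab} and give each pair at most one deflection, as in \cite{BN}. The rate of each angle is tamed by the total rate of the larger angles. This preserves both the coercivity estimate and order one.

\subsection*{Contribution}
Theorem \ref{thm:main} gives pathwise order exactly one in both $1/n$ and $1/N$, with constants independent of $d$. The scheme costs $O(N)$ operations per step and uses no derivatives or iterated integrals. Corollary \ref{cor:kac} gives the sharp rates for Kac's system. To our knowledge, both results are new for hard potentials without cutoff. They concern a finite time horizon, and the pathwise error is measured in $\mathcal L^1$ under a coupling.

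\subsection*{Notations}
We write $\br v=1+|v|$, $\mu(\psi)=\int\psi\,d\mu$ and $\|\cdot\|_m$ for the $\mathcal L^m(P)$ norm. For a collision of $v$ and $v_*$ with angle $\theta$, we put
\[
u=v-v_*,\qquad c=\cos(\theta/2),\qquad s=\sin(\theta/2),\qquad \Sigma=\br v+\br{v_*}.
\]
Thus $\theta/\pi\le s\le\min\{\theta/2,2^{-1/2}\}$, and both $|u|$ and $|u|^\eta$ are at most $\Sigma$.

The space $\X_j=(\R^d)^{j+1}$ of discrete paths carries the maximum norm $|\cdot|_\infty$. Paths $X,Y,X_*,Y_*$ have last entries $v,w,v_*,w_*$, and $(X,v')\in\X_{j+1}$ denotes $X$ with $v'$ appended. For a measure $\mu$ on $\X_j$, let $M_r(\mu)=\int\br v^r\mu(dX)$. For $\alpha\in\{1/2,1\}$ and an integer $\ell\ge0$, set
\[
[\psi]_{\alpha,\ell}=\sup_{X\ne Y,\ |v-w|\le1}\frac{|\psi(X)-\psi(Y)|}{|X-Y|_\infty^\alpha\br v^\ell},
\qquad
\|\sigma\|_{\alpha,\ell}=\sup_{[\psi]_{\alpha,\ell}\le1}\sigma(\psi),
\]
where $\sigma$ is a signed measure of total mass zero. Functions on $\R^d$ are the case $j=0$. The generic constant $K$ never depends on $n$, $N$, $d$ or the number $k$ of tagged particles.

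\section{Main result and relevant pre-requisites}

\subsection{Well-posedness}

\begin{asump}\label{as:nu}
The measure $\nu$ is non-zero, has no atoms, and satisfies $\int\theta^{1/2}\nu(d\theta)<\infty$.
\end{asump}

In $\R^3$, hard spheres correspond to $\eta=1$ and $\nu(d\theta)=\sin\theta\,d\theta$. A repulsive force proportional to the power $-\varsigma$ of the distance corresponds to
\[
\eta=\frac{\varsigma-5}{\varsigma-1},\qquad \nu(d\theta)\asymp\theta^{-1-2/(\varsigma-1)}\,d\theta .
\]
The hard potentials are those with $\varsigma>5$, and all of them satisfy Assumption \ref{as:nu}. As usual, angles above $\pi/2$ have been removed by exchanging the two outgoing particles, which leaves \eqref{eq:boltz} unchanged.

Let $p\ge2$ be the integer given by Lemma \ref{lem:key}. It depends only on $\nu$.

\begin{asump}\label{as:ic}
$E|x_0|^q<\infty$, where $q=64(4p+17)$.
\end{asump}

Both assumptions are in force throughout. We have not tried to optimise $q$.

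Solutions are understood in law. A c\`adl\`ag process $x$ with marginals $f_t$ solves \eqref{eq:sde} if
\begin{equation}\label{eq:mp}
\varphi(x_t)-\int_0^t\!\int Q\varphi(x_s,v_*)\,f_s(dv_*)\,ds
\end{equation}
is a martingale for every Lipschitz $\varphi$. Kac's system is defined by its martingale problem for compactly supported Lipschitz functions on $(\R^d)^N$.

\begin{prop}\label{prop:wp}
Equation \eqref{eq:sde} has a solution with $\sup_{t\le T}E|x_t|^q\le K$. It is unique in law among solutions with bounded $q$-th moments. Kac's system also exists and is unique in law.
\end{prop}

For the physical kernels this is essentially known; see \cite{FM,Hey22}. Appendix \ref{sec:app} contains a proof under the present assumptions.

\subsection{Tamed Scheme and Main Result}
Let $h=T/n$, $t_j=jh$ and $\Lambda(\theta)=\nu((\theta,\pi/2])$. Define the tamed rate
\begin{equation}\label{eq:tame}
B_h(u,\theta)=\frac{|u|^\eta}{\big(1+h|u|^\eta\Lambda(\theta)\big)^2}.
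\end{equation}
The scheme $(x_j^{i,N,n})$ starts from $N\ge2$ independent copies of $x_0$. Each step is performed as follows.
\begin{enumerate}
\item Draw a uniform permutation $\pi$ of $\{1,\dots,N\}$ and form the pairs $(\pi(2l-1),\pi(2l))$, $l\le N/2$. A given pair occurs with probability $\kappa_N$.
\item Independently for each pair with relative velocity $u\ne0$, draw $\xi$ uniformly from $(0,1)$ and set $\lambda=\xi/((1-\xi)h|u|^\eta)$.
\item If $\lambda<\Lambda(0)$, choose $\theta$ with $\Lambda(\theta)=\lambda$, draw $e$, and replace $(v,v_*)$ by $(v+a,v_*-a)$. Otherwise leave the pair unchanged, and put $\theta=0$ and $a=0$.
\end{enumerate}
The variable $\lambda$ has density $h|u|^\eta(1+h|u|^\eta\lambda)^{-2}$, and $\Lambda$ maps $\nu$ to Lebesgue measure on $(0,\Lambda(0))$. Hence the law of $\theta$ on $(0,\pi/2]$ is $hB_h(u,\theta)\nu(d\theta)$.

\begin{theorem}\label{thm:main}
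Let Assumptions \ref{as:nu} and \ref{as:ic} hold. There is a constant $K$, depending only on $T$, $\nu$ and $E|x_0|^q$, such that the following hold for all $n\ge1$ and $N\ge2$.
\begin{enumerate}
\item[(i)] For each $k\le N$, the scheme can be coupled with $k$ independent solutions $x^1,\dots,x^k$ of \eqref{eq:sde} so that
\[
\sum_{i=1}^kE\max_{0\le j\le n}\big|x^i_{t_j}-x^{i,N,n}_j\big|\le Kk^2\Big(\frac1n+\frac1N\Big).
\]
\item[(ii)] For every $1$-Lipschitz function $F$ on $\X_n$,
\[
\Big\|\frac1N\sum_{i=1}^NF\big(x^{i,N,n}_0,\dots,x^{i,N,n}_n\big)-EF(x_{t_0},\dots,x_{t_n})\Big\|_2\le K\Big(\frac1n+\frac1{\sqrt N}\Big).
\]
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:kac}
For each $k\le N$, Kac's system can be coupled with $k$ independent solutions of \eqref{eq:sde} so that
\begin{equation}\label{eq:kac1}
\sum_{i=1}^kE\sup_{t\le T}|x^i_t-x^{i,N}_t|\le\frac{Kk^2}N .
\end{equation}
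For every $1$-Lipschitz $\varphi$ on $\R^d$,
\begin{equation}\label{eq:kac2}
\sup_{t\le T}\Big\|\frac1N\sum_{i=1}^N\varphi(x^{i,N}_t)-f_t(\varphi)\Big\|_2\le\frac K{\sqrt N}.
\end{equation}
If $f_0$ is not a Dirac mass, the order in $N$ cannot be improved in \eqref{eq:kac2}, nor in \eqref{eq:kac1} with $k=2$.
\end{cor}

Both proofs are at the end of Section \ref{sec:rate}.

\begin{rem}
Let $d=3$. The empirical measure of Kac's system is the average of the empirical measures of its $k$-element subsets. By convexity, \eqref{eq:kac1} and the rate $k^{-1/3}$ for independent samples \cite[Theorem 1]{FG}, its expected $\mathcal W_1$ distance from $f_t$ is at most $K(k/N+k^{-1/3})$. Choosing $k$ of order $N^{3/4}$ gives $KN^{-1/4}$. Without cutoff, this improves the $\mathcal W_1$ rate implied by \cite{LXZ}. It does not reach the rate $N^{-1/3}$ known for hard spheres.
\end{rem}

\subsection{Relevant pre-requisites}
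The next four lemmas are proved in Appendix \ref{sec:app}. Part (c) of the first is a form of Tanaka's coupling \cite{Tan}.

\begin{lem}\label{lem:geo}
\begin{enumerate}
\item[(a)] We have $|a|=s|u|$ and $|u+ta|=\varrho_t|u|$ for $t\in[0,1]$, where $\varrho_t^2=1-(2t-t^2)s^2$. Collisions conserve momentum and energy, and $a(-u,\theta,\cdot)$ has the law of $-a(u,\theta,\cdot)$.
\item[(b)] $\br{v+a}\le c\br v+s\br{v_*}$ and $\br{v_*-a}\le s\br v+c\br{v_*}$.
\item[(c)] The jumps $a$ and $\tilde a$ for relative velocities $u$ and $\tilde u$ and a common angle can be coupled so that
\[
|a-\tilde a|\le s|u-\tilde u|,\qquad |(u+a)-(\tilde u+\tilde a)|\le c|u-\tilde u| .
\]
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:B}
Let $h\ge0$, $B=B_h(u,\theta)$, $\tilde B=B_h(\tilde u,\theta)$, $\delta=|u-\tilde u|$ and $R=|u|\vee|\tilde u|>0$.
\begin{enumerate}
\item[(a)] $B\le|u|^\eta$, $B$ is non-decreasing in $\theta$, and $h\int B\,d\nu\le1$.
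\item[(b)] $|B-\tilde B|\le R^{\eta-1}\delta$. If $|u|\ge2$ and $\delta\le1$, then also $|B-\tilde B|\le2B\delta/|u|$.
\item[(c)] $\int\theta\,(|u|^\eta-B)\,\nu(d\theta)\le Kh|u|^{2\eta}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:norm}
\begin{enumerate}
\item[(a)] If $[\varphi]_{\alpha,\ell}\le1$ on $\R^d$, then
\[
|\varphi(y+b)-\varphi(y)|\le
\begin{cases}|b|^\alpha\br y^\ell,&|b|\le1,\\[2pt]
2|b|\int_0^1(1+\br{y+tb})^\ell\,dt,&|b|>1.\end{cases}
\]
In particular, the increment of $\varphi$ in a collision, for either particle, is at most $K(|a|^\alpha+|a|)\Sigma^\ell\le K\theta^\alpha\Sigma^{\ell+1}$.
\item[(b)] Suppose that, whenever $|v-w|\le1$ and $|v_*-w_*|\le1$,
\[
|G(X,X_*)-G(Y,X_*)-G(X,Y_*)+G(Y,Y_*)|\le\br v^\ell\br{v_*}^\ell|X-Y|_\infty^{1/2}|X_*-Y_*|_\infty^{1/2}.
\]
Then $|(\sigma\otimes\sigma)(G)|\le\|\sigma\|_{1/2,\ell}^2$ for every $\sigma$ of mass zero for which the integrals converge absolutely.
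\end{enumerate}
\end{lem}

By (a), $[\psi]_{\alpha,\ell}\le1$ implies $|\psi(X)-\psi(0)|\le K(|X|_\infty+\br v^{\ell+1})$. All probability measures on path space below have a finite first moment and finite $M_{p+4}$. This makes every integral that we use absolutely convergent.

Let $X^i_j\in\X_j$ be the path of particle $i$ of the scheme up to step $j$, and let $\mu_j=N^{-1}\sum_i\delta_{X^i_j}$. We write $E_j$ for conditional expectation given the first $j$ steps.

\begin{lem}\label{lem:fluct}
In the step from $j$ to $j+1$, let $\zeta_{\mathsf p}$ be a function of the past, of the pair $\mathsf p$ and of its collision, with $|\zeta_{\mathsf p}|\le\theta_{\mathsf p}^{1/2}\Sigma_{\mathsf p}^r$. Put $\bar\zeta=N^{-1}\sum_{\mathsf p}\zeta_{\mathsf p}$. Then, for every even $m\ge2$,
\[
|E_j\bar\zeta|\le KhM_{r+1}(\mu_j),\qquad
E_j|\bar\zeta-E_j\bar\zeta|^m\le KhN^{-m/2}M_{m(r+1)}(\mu_j).
\]
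\end{lem}

We also use the following inequalities of Burkholder and Rosenthal \cite{Bur}. For martingale differences $\xi_j$ with respect to $(\mathcal F_j)$ and $m\ge2$,
\begin{equation}\label{eq:BR}
E\max_l\Big|\sum_{j\le l}\xi_j\Big|^m\le KE\Big(\sum_jE[\xi_j^2|\mathcal F_{j-1}]\Big)^{m/2}+K\sum_jE|\xi_j|^m,
\qquad
\Big\|\sum_j\xi_j\Big\|_m^2\le K\sum_j\|\xi_j\|_m^2 .
\end{equation}

\section{Moment bounds of the tamed scheme}

Let $Q_h$ be the operator in \eqref{eq:boltz} with $B_h(u,\theta)$ in place of $|u|^\eta$. For $\psi$ on $\X_{j+1}$, write
\[
\psi^+(X)=\psi(X,v),\qquad Q_h\psi(X,X_*)=Q_h[\psi(X,\cdot)](v,v_*).
\]
The mean-field version of one step maps a probability measure $\mu$ on $\X_j$ to the probability measure $\Phi\mu$ on $\X_{j+1}$ given by
\begin{equation}\label{eq:Phi}
(\Phi\mu)(\psi)=\mu(\psi^+)+h(\mu\otimes\mu)(Q_h\psi).
\end{equation}
It is the law of $(X,v+a)$ when $X$ and $X_*$ are independent with law $\mu$ and collide as in the scheme. Since $Q_h\psi(X,X)=0$, the particles satisfy
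\begin{equation}\label{eq:mean}
E_j\mu_{j+1}(\psi)=\mu_j(\psi^+)+N\kappa_N\,h(\mu_j\otimes\mu_j)(Q_h\psi),\qquad 0\le N\kappa_N-1\le2/N .
\end{equation}
Conservation of energy gives $M_2(\Phi^l\mu)\le2M_2(\mu)$ and $M_2(\mu_j)\le2M_2(\mu_0)$.

\begin{lem}\label{lem:mom}
For integers $r\ge2$ and $l\le n$,
\[
M_r(\Phi^l\mu)\le e^{KM_2(\mu)}M_r(\mu),\qquad E_jM_r(\mu_{j+1})\le\big(1+KhM_2(\mu_0)\big)M_r(\mu_j).
\]
Moreover, $(\Phi^nf_0)(|\cdot|_\infty)+E|X^1_n|_\infty\le K$.
\end{lem}

\begin{proof}
Lemma \ref{lem:geo}(b), the binomial formula and $c^r+s^r\le1$ give the Povzner-type bound
\[
\br{v+a}^r+\br{v_*-a}^r-\br v^r-\br{v_*}^r\le K\theta\big(\br v^{r-1}\br{v_*}+\br v\br{v_*}^{r-1}\big).
\]
Multiply by $B_h\le\Sigma$ and integrate. By symmetry,
\[
(\mu\otimes\mu)(Q_h\br\cdot^r)\le KM_2(\mu)M_r(\mu).
\]
The first two claims follow from \eqref{eq:Phi} and \eqref{eq:mean}. For the last, note that the mean size of the jump in one step, given the two velocities, is at most $Kh\Sigma^2$. Sum this over the steps.
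\end{proof}

Our stability constants will be exponential in the moments of $\mu_j$. We therefore need these moments to be bounded with high probability.

\begin{lem}\label{lem:good}
Let $r=4(p+4)$. There is a constant $A$, independent of $n$ and $N$, such that the event $\Omega_*=\{\max_{j\le n}M_r(\mu_j)\le A\}$ satisfies $P(\Omega_*^c)\le KN^{-4}$.
\end{lem}

\begin{proof}
Put $r'=8(r+1)$, so that $q=8r'$. Let $\Omega_0=\{M_{r'}(\mu_0)\le M_{r'}(f_0)+1\}$. By \eqref{eq:BR} with $m=8$, we have $P(\Omega_0^c)\le KN^{-4}$. On $\Omega_0$ the energy is bounded, so Lemma \ref{lem:mom} gives
\[
\max_{j\le n}E[1_{\Omega_0}M_{r'}(\mu_j)]\le K .
\]
Set $\xi_{j+1}=1_{\Omega_0}\big(M_r(\mu_{j+1})-E_jM_r(\mu_{j+1})\big)$. A collision changes $\br v^r+\br{v_*}^r$ by at most $K\theta\Sigma^r$. Apply Lemma \ref{lem:fluct} with $m=2$ and $m=8$, and then \eqref{eq:BR} and Jensen's inequality. This gives
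\[
E\max_l\Big|\sum_{j\le l}\xi_j\Big|^8\le KN^{-4}.
\]
Thus, outside an event of probability $KN^{-4}$, $\Omega_0$ occurs and all these partial sums are at most one. In that case Lemma \ref{lem:mom} yields $M_r(\mu_l)\le K+Kh\sum_{j<l}M_r(\mu_j)$, and Gr\"onwall's inequality completes the proof.
\end{proof}

\section{Rate of Convergence}\label{sec:rate}

For a probability measure $\rho$ on $\X_j$, the dual of the linearisation of $\Phi$ at $\rho$ is
\[
L_\rho\psi(X)=\psi^+(X)+h\int\big(Q_h\psi(X,X_*)+Q_h\psi(X_*,X)\big)\rho(dX_*).
\]
Since $\Phi$ is quadratic, for $\sigma=\mu'-\mu$ we have
\begin{equation}\label{eq:lin}
(\Phi\mu'-\Phi\mu)(\psi)=\sigma\big(L_{(\mu+\mu')/2}\psi\big)=\sigma(L_\mu\psi)+h(\sigma\otimes\sigma)(Q_h\psi).
\end{equation}
The following coercivity estimate takes the place of monotonicity.

\begin{lem}\label{lem:key}
There is an integer $p\ge2$, depending only on $\nu$, with the following property. For all integers $\ell\ge p$, $\alpha\in\{1/2,1\}$ and $\rho$ with $M_{\ell+2}(\rho)<\infty$,
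\[
[L_\rho\psi]_{\alpha,\ell}\le\big(1+KhM_{\ell+1}(\rho)\big)[\psi]_{\alpha,\ell},
\]
where $K$ depends only on $\ell$ and $\nu$.
\end{lem}

\begin{proof}
By Assumption \ref{as:nu}, we can choose $\theta_0\in(0,\pi/2)$ with
\begin{equation}\label{eq:theta0}
44\int_{(0,\theta_0)}\theta^{1/2}\nu(d\theta)\le\nu([\theta_0,\pi/2]).
\end{equation}
Put $u_0=2\pi/\theta_0>2$. Let $[\psi]_{\alpha,\ell}\le1$, and fix $X,Y\in\X_j$ with $\delta=|v-w|\le1$. Write $D=|X-Y|_\infty\ge\delta$.

For given $X_*$ and $\theta$, put $u=v-v_*$ and $\tilde u=w-v_*$. Let $B,\tilde B$ be the corresponding tamed rates, and couple $a,\tilde a$ by Lemma \ref{lem:geo}(c). Then
\begin{align}\label{eq:split}
L_\rho\psi(X)-L_\rho\psi(Y)={}&\Big(1-h\iint B\,d\nu\,d\rho\Big)\big(\psi(X,v)-\psi(Y,w)\big)\notag\\
&+h\iint E\big[BI_1+BI_2+(B-\tilde B)I_3\big]\,d\nu\,d\rho,
\end{align}
where
\begin{align*}
I_1&=\psi(X,v+a)-\psi(Y,w+\tilde a),\\
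I_2&=\psi(X_*,v_*-a)-\psi(X_*,v_*-\tilde a),\\
I_3&=\psi(Y,w+\tilde a)-\psi(Y,w)+\psi(X_*,v_*-\tilde a)-\psi(X_*,v_*).
\end{align*}
The first factor in \eqref{eq:split} is non-negative by Lemma \ref{lem:B}(a), and the difference it multiplies is at most $D^\alpha\br v^\ell$ in absolute value.

We collect lower-order terms in $H=\br v^{\ell-1}\br{v_*}^\ell$. The constants $K$ below may depend on $\ell$, so we keep the coefficient of $B\br v^\ell$ explicit.

\emph{The terms $I_1$ and $I_2$.} We have $|(v+a)-(w+\tilde a)|\le\delta$, so the two paths in $I_1$ are still at distance $D$. The paths in $I_2$ are at distance at most $s\delta$. Lemma \ref{lem:geo}(b) gives
\[
|I_1|\le D^\alpha\big(c^\ell\br v^\ell+K\theta H\big),\qquad
|I_2|\le D^\alpha\theta^\alpha\big(2^{-\ell/2}\br v^\ell+KH\big).
\]

\emph{The term $I_3$ when $|u|\le u_0$.} All points involved lie within a bounded distance of $v$. Hence $|I_3|\le K(\theta|\tilde u|)^\alpha\br v^\ell$ by Lemma \ref{lem:norm}(a). With $R=|u|\vee|\tilde u|\ge\delta/2$, Lemma \ref{lem:B}(b) gives
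\[
|B-\tilde B||I_3|\le K\delta R^{\alpha-1}\theta^\alpha\br v^\ell\le KD^\alpha\theta^\alpha\br v^\ell .
\]

\emph{The term $I_3$ when $|u|>u_0$.} Here $|B-\tilde B|\le2B\delta/|u|$ and $|u|/2\le|\tilde u|\le3|u|/2$. In particular $|\tilde a|\le\theta|u|$.

Suppose first that $|\tilde a|\le1$. Then $\theta/\pi\le s\le2/|u|$, so $\theta<\theta_0$. Also $|I_3|\le(\theta|u|)^\alpha(\br v^\ell+KH)$. Therefore
\[
|B-\tilde B||I_3|\le2BD^\alpha\theta^\alpha1_{\{\theta<\theta_0\}}\big(\br v^\ell+KH\big).
\]
Suppose next that $|\tilde a|>1$. Since $w+t\tilde a=v_*+(\tilde u+t\tilde a)$, Lemma \ref{lem:geo}(a) shows that
\[
1+\br{w+t\tilde a}\le\varrho_t\br v+2\br{v_*},\qquad 1+\br{v_*-t\tilde a}\le s\br v+2\br{v_*}.
\]
Lemma \ref{lem:norm}(a) then gives
\[
|B-\tilde B||I_3|\le4BD^\alpha\theta\big(\varepsilon_\ell(\theta)\br v^\ell+KH\big),\qquad
\varepsilon_\ell(\theta)=2^{-\ell/2}+\int_0^1\varrho_t^\ell\,dt\le2 .
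\]

\emph{Conclusion.} We have $\theta^\alpha\le2\theta^{1/2}$ and $BH\le\br v^\ell\br{v_*}^{\ell+1}$. Inserting the bounds into \eqref{eq:split}, we obtain
\[
|L_\rho\psi(X)-L_\rho\psi(Y)|\le D^\alpha\br v^\ell\Big(1+KhM_{\ell+1}(\rho)+h\iint Bg_\ell\,d\nu\,d\rho\Big),
\]
where
\[
g_\ell(\theta)=c^\ell-1+\theta^\alpha2^{-\ell/2}+2\theta^\alpha1_{\{\theta<\theta_0\}}+4\theta\varepsilon_\ell(\theta).
\]
On $(0,\theta_0)$ we have $g_\ell\le22\theta^{1/2}$ for every $\ell$. On $[\theta_0,\pi/2]$ we have $g_\ell\to-1$ uniformly as $\ell\to\infty$, because $\varrho_t$ decreases in $\theta$ and is less than one for $t>0$. Choose $p$ so that $g_\ell\le-1/2$ on this interval for all $\ell\ge p$ and both values of $\alpha$. Since $B$ is non-decreasing in $\theta$,
\[
\int Bg_\ell\,d\nu\le B_h(u,\theta_0)\Big(22\int_{(0,\theta_0)}\theta^{1/2}d\nu-\tfrac12\nu([\theta_0,\pi/2])\Big)\le0
\]
by \eqref{eq:theta0}. This proves the lemma.
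\end{proof}

By duality and \eqref{eq:lin}, for $\ell\in\{p,p+2\}$,
\begin{equation}\label{eq:stab}
\|\Phi\mu'-\Phi\mu\|_{\alpha,\ell}\le\big(1+KhM_{\ell+1}(\mu+\mu')\big)\|\mu'-\mu\|_{\alpha,\ell}.
\end{equation}
Next we show that the collision operator takes Lipschitz functions to functions with bounded mixed $1/2$-H\"older differences.

\begin{lem}\label{lem:reg}
Let $h\ge0$, $\ell\ge0$ and $[\psi]_{1,\ell}\le1$ on $\X_{j+1}$.
\begin{enumerate}
\item[(a)] For each $X\in\X_j$, the function $g=Q_h[\psi(X,\cdot)]$ on $\R^d\times\R^d$ satisfies
\[
[g(\cdot,v_*)]_{1/2,\ell+2}\le K\br{v_*}^{\ell+2},\qquad [g(v,\cdot)]_{1/2,\ell+2}\le K\br v^{\ell+2}.
\]
\item[(b)] $|(\sigma\otimes\sigma)(Q_h\psi)|\le K\|\sigma\|_{1/2,\ell+2}^2$ for $\sigma$ of mass zero on $\X_j$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof, let $v$ and $w$ first be free variables, not necessarily the last entries of $X$ and $Y$. Put
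\[
F_\theta(X,v,v_*)=B_h(u,\theta)\,E[\psi(X,v+a)-\psi(X,v)].
\]
For $|v-w|\le1$ and $|v_*-w_*|\le1$, we claim that
\begin{align}
|F_\theta(X,v,v_*)|&\le K\Sigma^{\ell+2}\theta,\label{eq:F0}\\
|F_\theta(X,v,v_*)-F_\theta(Y,w,v_*)|&\le K\Sigma^{\ell+2}\,|(X,v)-(Y,w)|_\infty,\label{eq:F1}\\
|F_\theta(X,v,v_*)-F_\theta(X,v,w_*)|&\le K\Sigma^{\ell+2}\,\theta|v_*-w_*|.\label{eq:F2}
\end{align}
The first bound follows from Lemma \ref{lem:norm}(a). For the other two, couple the jumps by Lemma \ref{lem:geo}(c). In both cases, the change of rate contributes at most
\[
K|B-\tilde B|\,\theta|\tilde u|\,\Sigma^\ell\le K\theta|u-\tilde u|\,\Sigma^{\ell+1}
\]
by Lemma \ref{lem:B}(b). In \eqref{eq:F1}, the collision does not increase the distance between the two paths. In \eqref{eq:F2}, the two paths after the collision differ by $|a-\tilde a|\le\theta|v_*-w_*|$. This proves the claim.

Now use $\min\{y,y'\}\le(yy')^{1/2}$. The bounds \eqref{eq:F0} and \eqref{eq:F1} show that an increment of $F_\theta$ in $v$ is at most $K\Sigma^{\ell+2}\theta^{1/2}|v-w|^{1/2}$. Integrating this and \eqref{eq:F2} against $\nu$ proves (a).

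For (b), take $v$ and $w$ to be the last entries of $X$ and $Y$. By \eqref{eq:F1} and \eqref{eq:F2}, the mixed difference of $F_\theta$ is at most
\[
K\Sigma^{\ell+2}\min\{|X-Y|_\infty,\theta|v_*-w_*|\}\le K\Sigma^{\ell+2}\theta^{1/2}|X-Y|_\infty^{1/2}|X_*-Y_*|_\infty^{1/2}.
\]
Integrate against $\nu$ and apply Lemma \ref{lem:norm}(b).
\end{proof}

Fix $k\ge1$ and a function $\Psi$ on $\X_n^k$ that is $1$-Lipschitz for the distance $\sum_{i\le k}|X^i-Y^i|_\infty$ and satisfies $\Psi(0)=0$. For $\mu$ on $\X_j$, define
\[
U_j(\mu)=(\Phi^{n-j}\mu)^{\otimes k}(\Psi).
\]

\begin{lem}\label{lem:taylor}
For every $A'$ there is a constant $K$ with the following property. If $M_{p+4}(\mu)\le A'$, there is a function $\psi_\mu$ on $\X_j$, depending measurably on $\mu$, such that $[\psi_\mu]_{1,p}\le Kk$ and
\[
|U_j(\mu')-U_j(\mu)-(\mu'-\mu)(\psi_\mu)|\le Kk^2\|\mu'-\mu\|_{1/2,p+2}^2
\]
whenever $M_{p+4}(\mu')\le A'$.
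\end{lem}

\begin{proof}
For $j\le l\le n$, put $\rho_l=\Phi^{l-j}\mu$ and $\sigma_l=\Phi^{l-j}\mu'-\rho_l$. Lemma \ref{lem:mom} bounds $M_{p+4}$ along both flows. Hence \eqref{eq:stab} gives
\begin{equation}\label{eq:sig}
\|\sigma_l\|_{1/2,p+2}\le K\|\sigma_j\|_{1/2,p+2}.
\end{equation}
Let $\psi_n(X)$ be the sum over $i\le k$ of $\Psi$ with $X$ in position $i$ and the other positions integrated against $\rho_n$. Then $[\psi_n]_{1,p}\le k$.

Consider the polynomial $t\mapsto(\rho_n+t\sigma_n)^{\otimes k}(\Psi)$ on $[0,1]$. Its derivative at zero is $\sigma_n(\psi_n)$. Its second derivative is a sum of $k(k-1)$ terms, each with $\sigma_n$ in two positions and probability measures in the others. A mixed difference of $\Psi$ with increments $D$ and $D'$ is at most $2\min\{D,D'\}\le2(DD')^{1/2}$. Lemma \ref{lem:norm}(b) therefore gives
\[
|U_j(\mu')-U_j(\mu)-\sigma_n(\psi_n)|\le k^2\|\sigma_n\|_{1/2,p+2}^2 .
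\]
Define $\psi_l=L_{\rho_l}\psi_{l+1}$ backwards, and set $\psi_\mu=\psi_j$. Lemma \ref{lem:key} gives $[\psi_l]_{1,p}\le Kk$, and \eqref{eq:lin} gives
\[
\sigma_n(\psi_n)=\sigma_j(\psi_j)+h\sum_{l=j}^{n-1}(\sigma_l\otimes\sigma_l)(Q_h\psi_{l+1}).
\]
Lemma \ref{lem:reg}(b) and \eqref{eq:sig} complete the proof.
\end{proof}

The last lemma controls the time discretisation.

\begin{lem}\label{lem:time}
Let $x$ be a solution of \eqref{eq:sde} with bounded $q$-th moments, and let $P_j$ be the law of $(x_{t_0},\dots,x_{t_j})$. Then
\[
\|P_n-\Phi^nf_0\|_{1,p}\le Kh,
\]
where $K$ also depends on the moment bound of $x$.
\end{lem}

\begin{proof}
The martingale property \eqref{eq:mp} extends to all $\varphi$ with $[\varphi]_{\alpha,\ell}\le1$ and $\ell\le p+2$. To see this, mollify $\varphi$ and compose it with the projection onto a large ball. The seminorms stay bounded, and Lemma \ref{lem:norm}(a) gives $|Q\varphi|\le K\Sigma^{\ell+2}$ uniformly. Dominated convergence then applies.

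Let $[\psi]_{1,p}\le1$ on $\X_{j+1}$. Put $X=(x_{t_0},\dots,x_{t_j})$ and $g=Q[\psi(X,\cdot)]$, and let $y$ be an independent copy of $x$. Conditioning at time $t_j$ in \eqref{eq:mp} gives
\[
P_{j+1}(\psi)=P_j(\psi^+)+\int_{t_j}^{t_{j+1}}Eg(x_t,y_t)\,dt .
\]
By Lemma \ref{lem:reg}(a) with $h=0$, the function $g$ is $1/2$-H\"older in each variable, with polynomial weights. Apply the extended martingale property first to $x$, conditionally on $X$ and $y$, and then to $y$, conditionally on $X$. This yields
\[
|Eg(x_t,y_t)-Eg(x_{t_j},y_{t_j})|\le Kh,\qquad t\in[t_j,t_{j+1}].
\]
Lemmas \ref{lem:B}(c) and \ref{lem:norm}(a) give $|g-Q_h[\psi(X,\cdot)]|\le Kh\Sigma^{p+3}$. Comparing with \eqref{eq:Phi}, we obtain
\[
\|P_{j+1}-\Phi P_j\|_{1,p}\le Kh^2 .
\]
Since $P_0=f_0$, the claim follows by iterating \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $\mathcal E=U_n(\mu_n)-U_0(f_0)$ satisfies
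\begin{equation}\label{eq:goal}
|E\mathcal E|\le Kk^2(h+N^{-1}),\qquad \|\mathcal E\|_2\le Kk^2(h+N^{-1/2}).
\end{equation}

\emph{Decomposition.} Reveal the initial velocities one at a time, and then the $n$ steps of the scheme. Put
\[
\mu^{(l)}=\frac1N\sum_{i\le l}\delta_{X^i_0}+\frac{N-l}Nf_0,\qquad 0\le l\le N.
\]
Since $U_j(\mu_j)=U_{j+1}(\Phi\mu_j)$,
\[
\mathcal E=\sum_{l=1}^N\big(U_0(\mu^{(l)})-U_0(\mu^{(l-1)})\big)+\sum_{j=0}^{n-1}\big(U_{j+1}(\mu_{j+1})-U_{j+1}(\Phi\mu_j)\big).
\]
We call the terms of the first sum \emph{sampling stages} and those of the second \emph{collision stages}. Each has the form $U(\rho')-U(\rho)$, where $\rho$ is known before the stage.

Take $r$, $A$ and $\Omega_*$ from Lemma \ref{lem:good}. At a sampling stage, let $\chi$ be the indicator of $\{M_r(\mu^{(l-1)})\le A+M_r(f_0)\}$. At a collision stage, let it be the indicator of $\{M_r(\mu_j)\le A\}$. In both cases $\chi$ is known before the stage. Put $\Gamma=\chi\,(\rho'-\rho)(\psi_\rho)$, with $\psi_\rho$ from Lemma \ref{lem:taylor}.

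By Lemma \ref{lem:norm}(a), $\chi\|\rho'-\rho\|_{1/2,p+2}\le KS$, where
\[
S=\frac{\br{X^l_0}^{p+3}}N\quad\text{or}\quad S=\chi\Big(h+\frac1N\sum_{\mathsf p}\theta_{\mathsf p}^{1/2}\Sigma_{\mathsf p}^{p+3}\Big)
\]
at a sampling or a collision stage, respectively. For the second bound, compare both $\mu_{j+1}$ and $\Phi\mu_j$ with the measure $\psi\mapsto\mu_j(\psi^+)$.

On $\Omega_*$, every $\chi$ equals one and every $\rho,\rho'$ has bounded $M_{p+4}$. Lemma \ref{lem:taylor} therefore gives
\begin{equation}\label{eq:dec}
\Big|\mathcal E-\sum\Gamma\Big|\le Kk^2\sum S^2\qquad\text{on }\Omega_*,
\end{equation}
where the sums run over all stages.

\emph{The linear terms.} At a sampling stage, $\Gamma$ has conditional mean zero and second moment at most $Kk^2/N^2$. At a collision stage, \eqref{eq:Phi} and \eqref{eq:mean} give $|E_j\Gamma|\le Kkh/N$. Lemma \ref{lem:fluct} bounds its conditional variance by $Kk^2h/N$. By orthogonality of martingale differences,
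\begin{equation}\label{eq:Gam}
\Big|E\sum\Gamma\Big|\le\frac{Kk}N,\qquad \Big\|\sum\Gamma\Big\|_2\le\frac{Kk}{\sqrt N}.
\end{equation}

\emph{The quadratic terms.} At a sampling stage, $S$ is independent of the past and $ES^m\le KN^{-m}$ for $m=2,4$. At a collision stage, Lemma \ref{lem:fluct} gives
\[
E_jS^2\le K(h^2+h/N),\qquad E_jS^4\le K(h^4+h/N^2).
\]
Split $\sum S^2$ into the sum of its conditional means and a martingale. We obtain
\begin{equation}\label{eq:S}
\Big\|\sum S^2\Big\|_2\le K(h+N^{-1})+K(h^3+N^{-2})^{1/2}\le K(h+N^{-1}).
\end{equation}

\emph{The exceptional event.} Conservation of energy implies $|X^i_n|_\infty^2\le NM_2(\mu_0)$ for every $i$. Together with Lemma \ref{lem:mom}, this gives $\|\mathcal E\|_4\le Kk\sqrt N$. Hence
\[
\|\mathcal E1_{\Omega_*^c}\|_2\le Kk\sqrt N\,P(\Omega_*^c)^{1/4}\le\frac{Kk}{\sqrt N}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:Gam}, the expectations of $|\mathcal E|1_{\Omega_*^c}$ and $|\sum\Gamma|1_{\Omega_*^c}$ are at most $Kk/N$. Now \eqref{eq:goal} follows from \eqref{eq:dec}--\eqref{eq:S}.

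\emph{Conclusion.} A $1$-Lipschitz $F$ has $[F]_{1,p}\le1$. Thus (ii) follows from Lemma \ref{lem:time} and \eqref{eq:goal} with $k=1$.

For (i), note that $EU_n(\mu_n)$ is the expectation of $\Psi$ at $k$ particles drawn with replacement. These draws can be coupled with draws without replacement so that the $i$-th draws differ with probability at most $(i-1)/N$. Exchangeability and Lemma \ref{lem:mom} give
\[
|EU_n(\mu_n)-E\Psi(X^1_n,\dots,X^k_n)|\le Kk^2/N .
\]
Applying Lemma \ref{lem:time} to one position at a time gives $|U_0(f_0)-P_n^{\otimes k}(\Psi)|\le Kkh$. Therefore
\[
|E\Psi(X^1_n,\dots,X^k_n)-P_n^{\otimes k}(\Psi)|\le Kk^2(h+N^{-1})
\]
for every $1$-Lipschitz $\Psi$. Kantorovich duality provides a coupling of the grid values with this expected distance. We extend it to the full processes using their conditional laws given those values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kac}]
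Fix $N$ and let $n\to\infty$ through powers of two. The proof of Proposition \ref{prop:wp} shows that the finite-dimensional laws of the scheme converge to those of Kac's system.

The couplings in Theorem \ref{thm:main}(i), restricted to each finite set of dyadic times, are tight. A diagonal subsequence therefore gives a coupling at all dyadic times. The supremum over these times is lower semicontinuous and determines the uniform distance between c\`adl\`ag paths. This proves \eqref{eq:kac1}. Theorem \ref{thm:main}(ii) and Fatou's lemma give \eqref{eq:kac2} at dyadic times, and right-continuity gives it at all times.

Suppose now that $f_0$ is not a Dirac mass. Let $\varphi$ be a coordinate with positive variance under $f_0$. By conservation of momentum, the left side of \eqref{eq:kac2} equals $(\operatorname{Var}\varphi(x_0)/N)^{1/2}$.

For \eqref{eq:kac1}, consider the functional
\[
J(x,y)=\sup_{t\le T}\min\{|x_t-x_{t-}|,\,|y_t-y_{t-}|\}.
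\]
It is $2$-Lipschitz in each path for the uniform norm. It vanishes almost surely for two independent solutions of \eqref{eq:sde}, since these have no fixed jump times.

In Kac's system, count the collisions between particles $1$ and $2$ with $\theta\ge\theta_0$ and $1/R<|u|<R$. The intensity of this count is at most a constant times $1/N$, so its second factorial moment is $O(N^{-2})$. Each $f_t$ has the same positive variance. By \eqref{eq:kac1}, for a suitable $R$ and all large $N$, the mean of the count is thus at least a positive constant times $1/N$. The same is then true of the probability that such a collision occurs, and hence of $EJ(x^{1,N},x^{2,N})$. No coupling can therefore improve the order $1/N$.
\end{proof}

\appendix
\section{Proof of Some Auxiliary Results}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:geo}]
From $a=-s^2u+sc|u|e$ we get $|a|=s|u|$, $|u+a|=c|u|$ and $a\cdot(u+a)=0$. These identities and the symmetry of $e$ prove (a).

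Next, $v+a=c^2v+s^2v_*+sc|u|e$ and $v\cdot e=v_*\cdot e$. Hence
\[
|v+a|^2=c^2|v|^2+s^2|v_*|^2+2sc\,|u|\,v_*\cdot e .
\]
The quantity $|u||v_*\cdot e|$ is at most the area of the parallelogram spanned by $v$ and $v_*$, and so at most $|v||v_*|$. Thus $|v+a|\le c|v|+s|v_*|$. Since $c+s\ge1$, (b) follows for $v+a$, and by symmetry for $v_*-a$.

Part (c) is immediate if $u=0$ or $\tilde u=0$. Otherwise, let $O$ be the rotation in a plane containing $u$ and $\tilde u$ that takes the direction of $u$ to that of $\tilde u$. Put $\mathsf T=(|\tilde u|/|u|)O$. Identifying the plane with $\mathbb C$ shows that $I-\mathsf T$ has operator norm $|u-\tilde u|/|u|$. The vector $\tilde a=\mathsf Ta$ has the required law. Apply $I-\mathsf T$ to $a$ and to $u+a$ to obtain the two bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:B}]
Part (a) follows from \eqref{eq:tame} and the change of variables $\lambda=\Lambda(\theta)$.

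As a function of $y=|u|^\eta$, the rate satisfies $|\partial_yB|\le B/y\le1$. Hence
\[
|B-\tilde B|\le\big||u|^\eta-|\tilde u|^\eta\big|\le R^{\eta-1}\delta,\qquad
|\log(B/\tilde B)|\le\big|\log(|u|/|\tilde u|)\big| .
\]
For $|u|\ge2$ and $\delta\le1$, the second bound gives $|\tilde B/B-1|\le\delta/(|u|-\delta)\le2\delta/|u|$. This proves (b).

Finally, $|u|^\eta-B\le2h|u|^{2\eta}\Lambda(\theta)$, and
\[
\int\theta\Lambda(\theta)\,\nu(d\theta)=\iint_{\theta<\theta'}\theta\,\nu(d\theta)\nu(d\theta')\le\Big(\int\theta^{1/2}d\nu\Big)^2 .
\]
This proves (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
In (a), the case $|b|\le1$ is the definition of the seminorm. If $|b|>1$, cut the segment into $\lceil|b|\rceil\le2|b|$ equal pieces. The increment over a piece is at most $(1+\br{y'})^\ell$ for every point $y'$ of that piece. Average over $y'$ and sum over the pieces.

For (b), fix $X,Y$ with $|v-w|\le1$. The function $G(X,\cdot)-G(Y,\cdot)$ has seminorm at most $\br v^\ell|X-Y|_\infty^{1/2}$. Hence $X\mapsto\sigma(G(X,\cdot))$ has seminorm at most $\|\sigma\|_{1/2,\ell}$. Integrate this function against $\sigma$.
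\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fluct}]
Condition on the first $j$ steps. Given $\pi$, the $\zeta_{\mathsf p}$ are independent, and
\[
E[|\zeta_{\mathsf p}|^m\,|\,\pi]\le Kh\Sigma_{\mathsf p}^{mr+1},\qquad m\ge1 .
\]
Also $\sum_{\mathsf p}\Sigma_{\mathsf p}^l\le KNM_l(\mu_j)$ for every $\pi$. This proves the first bound. With \eqref{eq:BR} and Jensen's inequality, it also gives
\[
E_j\big|\bar\zeta-E_j[\bar\zeta|\pi]\big|^m\le K\big((h/N)^{m/2}+hN^{1-m}\big)M_{m(r+1)}(\mu_j).
\]

It remains to treat $W(\pi)=\sum_{\mathsf p}g(\mathsf p)$, where $g(\mathsf p)$ is the mean of $\zeta_{\mathsf p}$ over the collision. We have $|g(\mathsf p)|\le Kh\Sigma_{\mathsf p}^{r+1}$. We use Maurey's martingale \cite{Mau}, which reveals $\pi(1),\pi(2),\dots$ in turn. Its $l$-th difference is
\[
E\big[W(\pi)-W(\pi\circ(l\ \,l'))\,\big|\,\pi(1),\dots,\pi(l)\big],
\]
where $l'$ is independent of $\pi$ and uniform on $\{l,\dots,N\}$. The expression inside involves at most four values of $g$. Given $l'$, each is taken at a uniformly distributed pair. The $\mathcal L^m$ norm of the difference is therefore at most $KhM_{m(r+1)}(\mu_j)^{1/m}$. The second inequality in \eqref{eq:BR} yields
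\[
E_j\big|(W-E_jW)/N\big|^m\le Kh^mN^{-m/2}M_{m(r+1)}(\mu_j).
\]
Since $h\le T$ and $m\ge2$, the two estimates prove the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
Consider the Markov chain with path law $\Phi^nf_0$, extended to be constant between grid points. Its $q$-th moments are bounded by Lemma \ref{lem:mom}. Its mean absolute jump in a step from $v$ is at most $Kh\br v^2$. By the Cauchy--Schwarz inequality, its expected variation over an interval of length $\epsilon$ after a stopping time is at most $K(\epsilon+h)^{1/2}$. Aldous' criterion \cite{Ald} gives tightness as $n\to\infty$.

For Lipschitz $\varphi$, the function $Q\varphi$ is continuous by Lemma \ref{lem:reg}(a). Moreover, $|Q\varphi|\le K\Sigma^2$ and $|Q_h\varphi-Q\varphi|\le Kh\Sigma^3$. The moment bounds allow us to pass to the limit in the martingale problem of the chain. Every limit point thus satisfies \eqref{eq:mp} and has $q$-th moments bounded by $K$. By Lemma \ref{lem:time}, any two solutions with bounded $q$-th moments have the same laws at finite sets of dyadic times. They therefore have the same law.

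For Kac's system, fix $N$. Since energy is conserved, we may work in a ball of $(\R^d)^N$, with constants $C$ depending on $N$ and on the ball. Let $\Theta$ be Lipschitz, and let $b_{\mathsf p}\in(\R^d)^N$ be the change caused by the pair $\mathsf p$ in one step of the scheme. Then
\[
\Big|\Theta\Big(V+\sum_{\mathsf p}b_{\mathsf p}\Big)-\Theta(V)-\sum_{\mathsf p}\big(\Theta(V+b_{\mathsf p})-\Theta(V)\big)\Big|
\le C\sum_{\mathsf p\ne\mathsf p'}|b_{\mathsf p}|^{1/2}|b_{\mathsf p'}|^{1/2},
\]
and the right side has expectation at most $Ch^2$. Together with Lemma \ref{lem:B}(c), this shows that the discrete generator applied to $\Theta$ converges uniformly on the ball to Kac's generator. Tightness follows as above. Every limit point of the scheme therefore solves Kac's martingale problem and has no fixed jump times.

For uniqueness, let $\mathsf P^\epsilon_t$ be the semigroup of the system with only the angles $\theta>\epsilon$. Its generator is bounded on the ball. Couple two copies by Lemma \ref{lem:geo}(c), using common collisions at the smaller of the two rates. A common collision increases their distance by at most $C\theta|u-\tilde u|$. The remaining collisions occur at rate at most $R^{\eta-1}|u-\tilde u|\,\nu(d\theta)$ and have size at most $C\theta R$, where $R=|u|\vee|\tilde u|$. Hence $\mathsf P^\epsilon_t$ increases Lipschitz constants by a factor at most $e^{Ct}$, uniformly in $\epsilon$.

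Let $V$ be any solution of Kac's martingale problem, and let $\Theta$ be Lipschitz with compact support. Applying the martingale problem to $\mathsf P^\epsilon_{t-s}\Theta(V_s)$ gives
\[
|E\Theta(V_t)-E\,\mathsf P^\epsilon_t\Theta(V_0)|\le C\int_0^\epsilon\theta\,\nu(d\theta)\longrightarrow0\qquad(\epsilon\to0).
\]
For every initial law, the one-dimensional distributions are thus unique. This implies uniqueness in law \cite[Theorem 4.4.2]{EK}. In particular, the scheme converges to Kac's system as $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ald} Aldous, D.: Stopping times and tightness. \emph{Ann. Probab.} \textbf{6} (1978), 335--340.

\bibitem{AB} Alfonsi, A. and Bally, V.: Construction of Boltzmann and McKean--Vlasov type flows (the sewing lemma approach). \emph{Ann. Appl. Probab.} \textbf{33} (2023).

\bibitem{Bab} Babovsky, H.: On a simulation scheme for the Boltzmann equation. \emph{Math. Methods Appl. Sci.} \textbf{8} (1986), 223--233.

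\bibitem{BKRS} Biswas, S., Kumar, C., Reisinger, C. and Schwarz, V.: Milstein-type schemes for McKean--Vlasov SDEs driven by Brownian motion and Poisson random measure (with super-linear coefficients). arXiv preprint (2024).

\bibitem{BN} Bobylev, A. V. and Nanbu, K.: Theory of collision algorithms for gases and plasmas based on the Boltzmann equation and the Landau--Fokker--Planck equation. \emph{Phys. Rev. E} \textbf{61} (2000), 4576--4586.

\bibitem{BP} Borghi, G. and Pareschi, L.: Wasserstein convergence rates for stochastic particle approximation of Boltzmann models. arXiv preprint (2025).

\bibitem{Bur} Burkholder, D. L.: Distribution function inequalities for martingales. \emph{Ann. Probab.} \textbf{1} (1973), 19--42.

\bibitem{CST} Chassagneux, J.-F., Szpruch, L. and Tse, A.: Weak quantitative propagation of chaos via differential calculus on the space of measures. \emph{Ann. Appl. Probab.} \textbf{32} (2022), 1929--1969.

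\bibitem{EK} Ethier, S. N. and Kurtz, T. G.: \emph{Markov Processes: Characterization and Convergence}. Wiley, New York (1986).

\bibitem{FG} Fournier, N. and Guillin, A.: On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields} \textbf{162} (2015), 707--738.

\bibitem{FH} Fournier, N. and Heydecker, D.: Stability, well-posedness and regularity of the homogeneous Landau equation for hard potentials. \emph{Ann. Inst. H. Poincar\'e C} \textbf{38} (2021), 1961--1987.

\bibitem{FM} Fournier, N. and Mischler, S.: Rate of convergence of the Nanbu particle system for hard potentials and Maxwell molecules. \emph{Ann. Probab.} \textbf{44} (2016), 589--627.

\bibitem{GM} Graham, C. and M\'el\'eard, S.: Stochastic particle approximations for generalized Boltzmann models and convergence estimates. \emph{Ann. Probab.} \textbf{25} (1997), 115--132.

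\bibitem{Gru} Gr\"unbaum, F. A.: Propagation of chaos for the Boltzmann equation. \emph{Arch. Ration. Mech. Anal.} \textbf{42} (1971), 323--345.

\bibitem{Hey19} Heydecker, D.: Pathwise convergence of the hard spheres Kac process. \emph{Ann. Appl. Probab.} \textbf{29} (2019), 3062--3127.

\bibitem{Hey22} Heydecker, D.: Kac's process with hard potentials and a moderate angular singularity. \emph{Arch. Ration. Mech. Anal.} \textbf{244} (2022), 699--759.

\bibitem{HJK} Hutzenthaler, M., Jentzen, A. and Kloeden, P. E.: Strong convergence of an explicit numerical method for SDEs with nonglobally Lipschitz continuous coefficients. \emph{Ann. Appl. Probab.} \textbf{22} (2012), 1611--1641.

\bibitem{Kac} Kac, M.: Foundations of kinetic theory. \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.} \textbf{3} (1956), 171--197.

\bibitem{Kol} Kolokoltsov, V. N.: \emph{Nonlinear Markov Processes and Kinetic Equations}. Cambridge University Press (2010).

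\bibitem{LXZ} Liu, C., Xu, L. and Zhang, A.: Rate of convergence of the Kac particle system for the Boltzmann equation with hard potentials. arXiv preprint (2024).

\bibitem{Mau} Maurey, B.: Construction de suites sym\'etriques. \emph{C. R. Acad. Sci. Paris S\'er. A-B} \textbf{288} (1979), A679--A681.

\bibitem{MM} Mischler, S. and Mouhot, C.: Kac's program in kinetic theory. \emph{Invent. Math.} \textbf{193} (2013), 1--147.

\bibitem{Nan} Nanbu, K.: Direct simulation scheme derived from the Boltzmann equation. I. Monocomponent gases. \emph{J. Phys. Soc. Japan} \textbf{49} (1980), 2042--2049.

\bibitem{Nee} Neelima, Biswas, S., Kumar, C., dos Reis, G. and Reisinger, C.: Well-posedness and tamed Euler schemes for McKean--Vlasov equations driven by L\'evy noise. arXiv:2010.08585 (2020).

\bibitem{NNS} Neufeld, A., Nguyen, T. A. and Schmocker, P.: Multilevel Picard approximations for McKean--Vlasov stochastic differential equations with jumps. arXiv:2610.10863 (2026).

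\bibitem{Nor} Norris, J.: A consistency estimate for Kac's model of elastic collisions in a dilute gas. \emph{Ann. Appl. Probab.} \textbf{26} (2016), 1029--1081.

\bibitem{Tan} Tanaka, H.: Probabilistic treatment of the Boltzmann equation of Maxwellian molecules. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{46} (1978), 67--105.
\end{thebibliography}

\end{document}
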